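# Approximate fixed points without local convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barroso, Kalenda and Rebouças proved that a sequentially continuous map $f\colon C\to\overline C$ with totally bounded range, on a convex subset of a locally convex space, has an approximate fixed point net. We prove this in every topological vector space, also for convex-valued maps, with bounds that depend only on the covering numbers of the range. We deduce that a convex set in any topological vector space has the approximate fixed point property if and only if it is totally bounded. The proof uses only midpoints and homology modulo 2. It gives a short proof of Schauder's conjecture that is independent of Cauty's work. It also shows that every locally connected continuum with a continuous mean has the fixed point property.

## 1. Introduction

Vector spaces are real. A topological vector space (TVS) need not be Hausdorff or locally convex. An *approximate fixed point net* for $f\colon C\to\overline C$ is a net $(x_\alpha)$ in $C$ with $x_\alpha-f(x_\alpha)\to0$.

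### Previous results

Lin and Sternfeld [LS] showed that a convex set in a normed space is totally bounded exactly when all its Lipschitz self-maps have approximate fixed points. In locally convex spaces, Park [P] obtained approximate fixed points for continuous maps, and for semicontinuous convex-valued maps, with totally bounded range. Barroso, Kalenda and Rebouças [BKR, Theorems 2.1 and 3.2] weakened continuity to sequential continuity in the single-valued case. They also proved a converse for bounded sets [BKR, Theorem 2.3]. Without local convexity, Idzik [I] obtained approximate fixed points under the stronger hypothesis that the range is *convexly* totally bounded.

Removing local convexity altogether includes Schauder's conjecture (Scottish Book, Problem 54), which says that compact convex sets in Hausdorff TVS have the fixed point property. Cauty's first proof [C1], elaborated in [D1], contains an error, acknowledged in [C3]. His second approach [C2, C3] uses algebraic absolute neighbourhood retracts. It treats continuous maps whose range lies in a compact subset of the domain, for convex sets and more generally for locally equiconnected spaces. These are the strongest earlier statements known to me. Their proofs are not universally accepted; see [DSZ, Problem 54] and [D2]. We do not use them.

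### New results

A set $C$ in a TVS is *almost convex* if, for all $x_1,\dots,x_n\in C$ and every neighbourhood $V$ of $0$, there are $z_i\in x_i+V$ with $\operatorname{co}\{z_1,\dots,z_n\}\subset C$. Convex sets are almost convex.

Call a set-valued map $\Phi$ on $C$ *finitely upper semicontinuous* if $\Phi\circ\pi$ is upper semicontinuous for every affine map $\pi$ from a Euclidean simplex into $C$. Every sequentially continuous single-valued map has this property, because simplices are metrizable.

**Theorem 1.** *Let $C$ be a nonempty almost convex subset of an arbitrary TVS. Let $\Phi$ be a finitely upper semicontinuous map on $C$ whose values are nonempty convex subsets of $\overline C$. If $\Phi(C)=\bigcup_x\Phi(x)$ is totally bounded, then*
$$0\in\overline{\{x-y:\ x\in C,\ y\in\Phi(x)\}}.$$
*In particular, every sequentially continuous $f\colon C\to\overline C$ with totally bounded range has an approximate fixed point net.*

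This contains [BKR, Theorem 2.1]. Applied to the weaker of the two topologies there, it also contains [BKR, Theorem 3.2]. The maps allowed here need not be continuous, and even continuous ones need not extend to a completion. The compact case follows at once.

**Corollary 2.** *Let $C$ be a nonempty convex subset of a Hausdorff TVS and let $K\subset C$ be compact. Every upper semicontinuous map on $C$ whose values are nonempty closed convex subsets of $K$ has a fixed point. In particular, Schauder's conjecture holds.*

An *F-seminorm* is a nonnegative subadditive function $\|\cdot\|$ such that $\|\lambda x\|\le\|x\|$ for $|\lambda|\le1$, and $\|\lambda x\|\to0$ as $\lambda\to0$. Every neighbourhood of $0$ in a TVS contains a ball of a continuous F-seminorm.

For a nonempty totally bounded set $T$ in a pseudometric space, let $\nu(t)$ be the least number of sets of diameter at most $t$ that cover $T$. For $r>0$ put
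$$N=\nu(r),\qquad \delta=\frac r{6N},\qquad D=\nu(4^{-N}\delta)^{2^N},\qquad k=D+N.\tag{1}$$
A map is *$\eta$-continuous* if every point has a neighbourhood whose image has diameter at most $\eta$. Theorem 1 comes from the following uniform statement.

**Theorem 3.** *Let $T$ be a nonempty totally bounded set in an F-seminormed space, and let $\varepsilon>0$. Take $r=\varepsilon/6$ in (1) and put*
$$\eta=\frac{r}{6k\,4^{N}},\qquad M=\nu(\eta)^{2^N}.$$
*Let $\Delta\subset\mathbb R^M$ be the standard simplex with $M$ vertices. There are $a_1,\dots,a_M\in\operatorname{co}T$ such that, for every $\eta$-continuous $g\colon\Delta\to T$, some $u\in\Delta$ satisfies*
$$\Big\|\sum_i u_ia_i-g(u)\Big\|<\varepsilon.$$

Thus one polytope serves all maps into $T$, and its number of vertices is bounded in terms of $\varepsilon$ and $\nu$ alone.

The converse in [BKR] also extends to all TVS.

**Theorem 4.** *A nonempty convex subset $C$ of a TVS is totally bounded if and only if every continuous $f\colon C\to C$ has an approximate fixed point net. If $C$ is bounded, "continuous" may be replaced by "uniformly continuous".*

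Finally, the method needs neither a linear structure nor local contractibility. A *mean* on a set $X$ is a map $m\colon X\times X\to X$ with $m(x,y)=m(y,x)$ and $m(x,x)=x$.

**Theorem 5.** *Every nonempty compact, connected, locally connected Hausdorff space with a continuous mean has the fixed point property. In particular, so does every nonempty compact connected Hausdorff topological lattice.*

Dyer and Shields [DS] proved the lattice statement in finite dimensions. Local connectedness cannot be omitted from the first assertion: the dyadic solenoid has the mean $(x+y)/2$ and has translations without fixed points.

To my knowledge, Theorems 1, 3, 4 and 5 are new. For Corollary 2, only the proof is claimed to be new.

### Method and credit

Without local convexity, a convex combination of $n$ small vectors can have $n$ times their size. The usual proof therefore fails when the nerve of a cover has large dimension. We show that a mod 2 cycle of large dimension bounds a chain made of midpoints of nearby points, at a cost independent of the dimension. Repeating this, we approximate the identity by chain maps that vanish above a fixed dimension, at arbitrarily fine scales. The Hopf trace formula finishes the proof.

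Using chain maps in place of continuous approximations goes back to Lefschetz and Begle [B]. Cauty [C2] brought it to Schauder's problem. Lemma 6 localizes the classical fact that the diagonal map into a symmetric square kills mod 2 homology in positive degrees; compare [S] for means. The induction in Proposition 8 is a variant of Kelly's argument on chain maps that vanish in homology [Ke].

**All chains and homology groups have coefficients in $\mathbb F_2$.** We write $\mathsf C(K)$ for the simplicial chain complex of $K$. The vertices of a chain are the vertices of the simplices occurring in it.

## 2. Filling cycles with midpoints

**Lemma 6.** *Let $n\ge1$, and let $L$ be a finite simplicial complex whose vertices are coloured with at most $n$ colours. Let $W\subset|L|\times|L|$ be the union of the products $\sigma\times\tau$ of closed simplices that have a colour in common. Let $\mu\colon W\to Y$ be continuous, with $\mu(x,y)=\mu(y,x)$. Then $x\mapsto\mu(x,x)$ induces the zero map $H_n(|L|)\to H_n(Y)$.*

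*Proof.* We first associate singular chains with convex polytopes. If $\dim Q=j$, let $[Q]_j$ be the sum of the affine singular simplices $(b_{Q_0},\dots,b_{Q_j})$ over all complete flags of faces $Q_0\subset\dots\subset Q_j=Q$. Here $b_F$ is the average of the vertices of $F$. If $Q$ is empty or $\dim Q<j$, put $[Q]_j=0$. This construction commutes with affine isomorphisms. When $\dim Q=j$, the boundary of $[Q]_j$ is the sum of $[F]_{j-1}$ over the facets $F$ of $Q$.

Suppose that a polytope $Q\subset\mathbb R^{n+1}$ is the intersection of finitely many closed half-spaces with pairwise distinct boundary hyperplanes $P_i$. Then
$$\partial[Q]_{n+1}=\sum_i[Q\cap P_i]_n.\tag{2}$$
Indeed, if $\dim Q=n+1$, each facet lies in exactly one $P_i$. If $\dim Q\le n$, both sides vanish: an $n$-dimensional set $Q\cap P_i$ would contain a point on no other $P_l$, and $Q$ would contain a half-ball about that point.

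Choose affinely independent points $w_1,\dots,w_n\in\mathbb R^{n-1}$, one for each colour. Define a map
$$G=(G',G'')\colon|L|\to\mathbb R^{n-1}\times\mathbb R,$$
affine on each simplex, by sending each vertex of colour $i$ to a point near $(w_i,0)$. Disjoint faces of $\operatorname{co}\{w_1,\dots,w_n\}$ are a positive distance apart. So, taking the points close enough and in general position, we can arrange that:

* simplices with no common colour have disjoint images under $G'$;
* $G$ is injective on each $n$-simplex;
* $G'$ is injective on each $(n-1)$-simplex.

For simplices $\sigma,\tau$ define the polytopes
$$Q(\sigma,\tau)=\{(x,y)\in\sigma\times\tau:\ G'x=G'y,\ G''x\le G''y\},$$
$$Z(\sigma,\tau)=\{(x,y)\in\sigma\times\tau:\ Gx=Gy\}.$$
They lie in $W$, by the first property of $G$.

Let $\sigma,\tau$ be $n$-simplices, possibly equal. The map $(x,y)\mapsto(G'x,G''x,G''y)$ identifies $Q(\sigma,\tau)$ with
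$$\{(u,a,b)\in\mathbb R^{n-1}\times\mathbb R\times\mathbb R:\ (u,a)\in G\sigma,\ (u,b)\in G\tau,\ a\le b\}.$$
By the third property of $G$, the image of an $(n-1)$-simplex $\rho$ spans the graph of an affine function $\ell_\rho$ on $\mathbb R^{n-1}$. The defining hyperplanes of this polytope are therefore $a=\ell_\rho(u)$ for the facets $\rho$ of $\sigma$, then $b=\ell_\rho(u)$ for the facets $\rho$ of $\tau$, and finally $a=b$. They are pairwise distinct. By (2),
$$\partial[Q(\sigma,\tau)]_{n+1}
=\sum_{\rho\text{ facet of }\sigma}[Q(\rho,\tau)]_n
+\sum_{\rho\text{ facet of }\tau}[Q(\sigma,\rho)]_n
+[Z(\sigma,\tau)]_n.$$

Let $z$ be a simplicial $n$-cycle, viewed as a set of $n$-simplices. Sum this identity over all ordered pairs $\sigma,\tau\in z$. Each $(n-1)$-simplex lies in an even number of members of $z$, so the first two sums contribute zero. Thus
$$\sum_{\sigma,\tau\in z}[Z(\sigma,\tau)]_n$$
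is a boundary in $W$.

Apply $\mu_\#$. The exchange of coordinates maps $Z(\sigma,\tau)$ affinely onto $Z(\tau,\sigma)$. Since $\mu$ is symmetric, the terms with $\sigma\ne\tau$ cancel in pairs. Since $G$ is injective on $\sigma$, the polytope $Z(\sigma,\sigma)$ is the diagonal copy of $\sigma$. Hence the image of $\sum_{\sigma\in z}[\sigma]_n$ under $x\mapsto\mu(x,x)$ is a boundary. This sum is the barycentric subdivision of $z$ and represents its homology class. ∎

For the rest of this section and the next, $(X,d)$ is a pseudometric space with a mean $m$ satisfying
$$d\big(m(x,y),m(x',y')\big)\le2d(x,x')+2d(y,y').\tag{3}$$
The midpoint map of an F-seminormed space is an example. For $A\subset X$, let $R(A,t)$ be the Vietoris–Rips complex. Its simplices are the finite nonempty subsets of $A$ of diameter at most $t$.

**Lemma 7.** *Suppose that $A\subset X$ is covered by $D\ge1$ sets of diameter at most $\delta$. Let $t>0$ and*
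$$A'=\{m(x,y):\ x,y\in A,\ d(x,y)\le\delta+2t\}\supset A.$$
*Then every $n$-cycle of $R(A,t)$ with $n\ge D$ bounds in $R(A',4t)$.*

*Proof.* Let $L\subset R(A,t)$ be a finite subcomplex carrying the cycle. Colour each vertex by a member of the cover that contains it.

Suppose that $\sigma,\tau\in L$ have a common colour. Then $d(a,b)\le\delta+2t$ for all vertices $a\in\sigma$ and $b\in\tau$. By (3), the set $m(\sigma\times\tau)$ of the points $m(a,b)$ is a simplex of $R(A',4t)$. In barycentric coordinates, the formula
$$\mu\Big(\sum_a x_a\langle a\rangle,\ \sum_b y_b\langle b\rangle\Big)=\sum_{a,b}x_ay_b\,\langle m(a,b)\rangle$$
therefore defines a continuous symmetric map $W\to|R(A',4t)|$.

For $x\in|\sigma|$, both $x$ and $\mu(x,x)$ lie in the simplex spanned by $m(\sigma\times\sigma)$. So $x\mapsto\mu(x,x)$ is linearly homotopic to the inclusion of $|L|$. Apply Lemma 6. ∎

## 3. Reduction to bounded dimension

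Let $T\subset X$ be nonempty and totally bounded. Put $T_0=T$ and $T_{j+1}=m(T_j\times T_j)\supset T_j$. If $p$ sets of diameter at most $t$ cover $T_j$, then by (3), $p^2$ sets of diameter at most $4t$ cover $T_{j+1}$. Hence
$$T_j\text{ is covered by }\nu(4^{-j}t)^{2^j}\text{ sets of diameter at most }t.\tag{4}$$

**Proposition 8.** *Let $r>0$, and define $N,\delta,D,k$ by (1). For every $0<t\le4^{-N}\delta$ there is a chain map*
$$\psi\colon\mathsf C(R(T,t))\to\mathsf C(R(T_N,4^Nt))$$
*such that:*

1. *$\psi(x)=x$ for each vertex $x$;*
2. *every vertex of $\psi(\sigma)$ is within $5r$ of every vertex of $\sigma$;*
3. *$\psi(\sigma)=0$ whenever $\dim\sigma\ge k$.*

The essential point is that $k$ does not depend on $t$.

*Proof.* Choose $p_1,\dots,p_N\in T$ such that each point of $T$ is within $r$ of some $p_i$. Give each simplex $\sigma$ of $R(T,t)$ the label
$$S(\sigma)=\{i:\ d(x,p_i)\le2r\text{ for all }x\in\sigma\}.$$
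Labels are nonempty because $t\le r$. If $\rho$ is a face of $\sigma$, then $S(\rho)\supset S(\sigma)$.

For nonempty $S\subset\{1,\dots,N\}$ and $0\le j\le N$, put
$$A_j(S)=\{x\in T_j:\ d(x,p_i)\le2r+6j\delta\text{ for all }i\in S\},$$
$$L_j(S)=R(A_j(S),4^jt).$$
These complexes increase with $j$ and decrease as $S$ grows.

By (4), the set $A_j(S)\subset T_N$ is covered by $D$ sets of diameter at most $\delta$. Also $4^jt\le\delta$, and $d(x,y)\le3\delta$ implies $d(m(x,y),x)\le6\delta$. Lemma 7 therefore gives, for $j<N$:
$$\text{every cycle of }L_j(S)\text{ of dimension at least }D\text{ bounds in }L_{j+1}(S).\tag{5}$$

We construct chain maps $\psi_0,\dots,\psi_N$ into $\mathsf C(R(T_N,4^Nt))$, each the identity on vertices, such that:

* **(a$_j$)** $\psi_j(\sigma)\in\mathsf C(L_j(S(\sigma)))$ for every $\sigma$;
* **(b$_j$)** $\psi_j(\sigma)=0$ if $|S(\sigma)|>N-j$ and $\dim\sigma\ge D+j$.

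Let $\psi_0$ be the inclusion. Condition (b$_0$) is vacuous. Suppose that $\psi_j$ is given, where $j<N$, and put $n_0=D+j\ge1$.

Fix $S$ with $|S|=N-j$. Let $V$ be the span of the simplices whose label is exactly $S$. Let $\partial'$ be the boundary operator on $V$ with the faces of strictly larger label deleted. Then $(V,\partial')$ is a chain complex: it is the quotient of the subcomplex with labels containing $S$ by the subcomplex with labels strictly containing $S$. By (b$_j$),
$$\partial\psi_jc=\psi_j\partial'c\qquad(c\in V_n,\ n>n_0).\tag{6}$$

Choose vector space decompositions $V_n=B_n\oplus U_n\oplus Y_n$, where $B_n=\partial'V_{n+1}$ and $B_n\oplus U_n=\ker(\partial'|_{V_n})$. Then $\partial'\colon Y_{n+1}\to B_n$ is an isomorphism. Define linear maps $h\colon V_n\to\mathsf C_{n+1}(L_{j+1}(S))$ as follows.

* On $B_n$ with $n\ge n_0$, put $h(\partial'y)=\psi_jy$ for $y\in Y_{n+1}$.
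* On $U_n$ with $n>n_0$, choose $h$ on a basis so that $\partial h=\psi_j$. This is possible by (a$_j$), (6) and (5).
* On all remaining summands, put $h=0$.

Then
$$\partial h+h\partial'=\psi_j\quad\text{on }V_n\text{ for }n>n_0.\tag{7}$$
On $U_n$ and $Y_n$ this holds by definition. For $c=\partial'y\in B_n$ with $y\in Y_{n+1}$, equation (6) gives $\partial hc=\partial\psi_jy=\psi_jc$.

Do this for every $S$ of size $N-j$, and let $h$ vanish on simplices whose labels have any other size. Put
$$\psi_{j+1}=\psi_j+\partial h+h\partial.$$
This is a chain map. It is the identity on vertices, since $h=0$ in degree $0$. It satisfies (a$_{j+1}$), since for every face $\rho$ of $\sigma$, including $\sigma$ itself,
$$h(\rho)\in\mathsf C(L_{j+1}(S(\rho)))\subset\mathsf C(L_{j+1}(S(\sigma))).$$

If $|S(\sigma)|>N-j$, then $h$ vanishes on $\sigma$ and its faces, so $\psi_{j+1}\sigma=\psi_j\sigma$. If $|S(\sigma)|=N-j$, then $h\partial\sigma=h\partial'\sigma$, so (7) gives $\psi_{j+1}\sigma=0$ when $\dim\sigma>n_0$. This proves (b$_{j+1}$).

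Take $\psi=\psi_N$. Since labels are nonempty, (b$_N$) is assertion 3. For $i\in S(\sigma)$, the vertices of $\sigma$ are within $2r$ of $p_i$, and those of $\psi(\sigma)$ are within $2r+6N\delta=3r$ of $p_i$. This gives assertion 2. ∎

We shall combine the proposition with the following consequence of the Hopf trace formula.

**Trace principle.** *Let $K$ be a finite connected simplicial complex. Let $\Theta\colon\mathsf C(K)\to\mathsf C(K)$ be an augmentation-preserving chain map that induces zero on $H_n(K)$ for all $n>0$. Then some simplex $\sigma$ occurs in $\Theta(\sigma)$.*

Indeed, over $\mathbb F_2$ the sum of the traces on chains equals the sum of the traces on homology, which is $1$. So some diagonal entry of $\Theta$ is nonzero.

## 4. Approximate fixed points

**Proof of Theorem 3.** Use $d(x,y)=\|x-y\|$ and $m(x,y)=(x+y)/2$. Put $s=4^N\eta=r/(6k)$. Since $s\le\delta$, Proposition 8 applies with $t=\eta$ and gives a chain map $\psi$.

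By (4) there are points $a_1,\dots,a_M\in T_N\subset\operatorname{co}T$, not necessarily distinct, and a map $q\colon T_N\to\{1,\dots,M\}$ with $\|y-a_{q(y)}\|\le s$. Regard $q$ as a simplicial map from $R(T_N,s)$ to the full simplex $\Delta$.

Let $g\colon\Delta\to T$ be $\eta$-continuous. By the Lebesgue number lemma, there is an iterated barycentric subdivision $K$ of $\Delta$ such that the restriction of $g$ to its vertices is a simplicial map $K\to R(T,\eta)$. Let $\operatorname{Sd}$ be the subdivision chain map, and let $\Theta$ be the composition
$$\mathsf C(K)\xrightarrow{g_\#}\mathsf C(R(T,\eta))\xrightarrow{\psi}\mathsf C(R(T_N,s))\xrightarrow{q_\#}\mathsf C(\Delta)\xrightarrow{\operatorname{Sd}}\mathsf C(K).$$
It preserves augmentation, and $K$ is acyclic. By the trace principle, some simplex $\sigma$ occurs in $\Theta(\sigma)$. Hence some simplex $\tau$ occurs in $\psi(g_\#\sigma)$ such that $\sigma$ lies in the face $q(\tau)$ of $\Delta$. By assertion 3 of the proposition, $\tau$ has at most $k$ vertices.

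Take a vertex $u$ of $\sigma$ and a vertex $y$ of $\tau$. The coordinates $u_i$ vanish for $i\notin q(\tau)$, and $\|a_i-y\|\le2s$ for $i\in q(\tau)$. Therefore
$$\Big\|\sum_iu_ia_i-y\Big\|\le\sum_{i\in q(\tau)}\|a_i-y\|\le2sk=\frac r3.$$
Assertion 2 gives $\|y-g(u)\|\le5r$. Thus $\|\sum_iu_ia_i-g(u)\|<6r=\varepsilon$. ∎

**Proof of Theorem 1.** Fix a continuous F-seminorm and $\varepsilon>0$. It suffices to find $x\in C$ and $y\in\Phi(x)$ with $\|x-y\|<3\varepsilon$. Apply Theorem 3 to $T=\Phi(C)$, obtaining $\eta$, $M$ and $a_1,\dots,a_M$.

The set $\overline C$ is convex, because any two of its points can be approximated by the endpoints of a segment in $C$. Thus $a_i\in\overline C$. By almost convexity, choose $z_i$ with $\|z_i-a_i\|<\varepsilon/M$ and $\operatorname{co}\{z_1,\dots,z_M\}\subset C$. Put $\pi(u)=\sum_iu_iz_i$. Then
$$\Big\|\pi(u)-\sum_iu_ia_i\Big\|<\varepsilon\qquad(u\in\Delta).\tag{8}$$
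For single-valued $\Phi$, we finish by taking $g=\Phi\circ\pi$ in Theorem 3. In general we use Kakutani's piecewise affine approximation.

Each $w\in\Delta$ has an open neighbourhood $O_w$ such that, for $u\in O_w$, we have $\|\pi(u)-\pi(w)\|<\varepsilon$ and each point of $\Phi(\pi(u))$ is within $\eta/(3M)$ of a point of $\Phi(\pi(w))$. Triangulate $\Delta$ so that each simplex lies in some $O_w$. Choose $\ell(v)\in\Phi(\pi(v))$ at each vertex $v$, and extend $\ell$ affinely over the simplices. The map $\ell$ is continuous.

For $u\in\Delta$, choose a simplex containing $u$, and a point $w(u)$ such that this simplex lies in $O_{w(u)}$. The point $\ell(u)$ is a convex combination of at most $M$ points, each within $\eta/(3M)$ of a point of the convex set $\Phi(\pi(w(u)))$. Hence there is
$$g(u)\in\Phi(\pi(w(u)))\subset T\quad\text{with}\quad\|g(u)-\ell(u)\|\le\eta/3.$$
Since $\ell$ is continuous, $g$ is $\eta$-continuous. Let $u$ be given by Theorem 3, and put $x=\pi(w(u))$ and $y=g(u)$. Then $y\in\Phi(x)$. Since $\|x-\pi(u)\|<\varepsilon$, inequality (8) gives $\|x-y\|<3\varepsilon$. ∎

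**Proof of Corollary 2.** Call the map $\Phi$. Theorem 1 gives nets $x_\alpha\in C$ and $y_\alpha\in\Phi(x_\alpha)$ with $x_\alpha-y_\alpha\to0$. Pass to a subnet with $y_\alpha\to y\in K$. Then $x_\alpha\to y$. By upper semicontinuity, $y\in\overline{\Phi(y)+V}$ for every neighbourhood $V$ of $0$. Since $\Phi(y)$ is closed, $y\in\Phi(y)$. ∎

## 5. Proof of Theorem 4

Theorem 1 handles totally bounded sets. Suppose that $C$ is a convex subset of a TVS $E$ and is not totally bounded. Then there are a continuous F-seminorm, $\varepsilon>0$ and a countably infinite set $A\subset C$ with
$$\|a-b\|>32\varepsilon\qquad(a,b\in A,\ a\ne b).\tag{9}$$
Distances and total boundedness in this section refer to this F-seminorm.

### A continuous map without approximate fixed points

We use a polygonal ray, as in [Kl] and [DM], with uniform control on its separation.

**Claim.** *If $K$ is totally bounded and $B\subset A$ is infinite, there is an infinite $B'\subset B$ such that $\operatorname{dist}([a,b],K)\ge\varepsilon$ for all distinct $a,b\in B'$.*

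Suppose not. Enumerate $B$, take a finite $\varepsilon$-net of $K$, and apply Ramsey's theorem to pairs. We obtain a point $p$ and distinct points $b_1,b_2,\dots\in B$ such that $u_i=b_i-p$ satisfy
$$\|(1-\theta_{ij})u_i+\theta_{ij}u_j\|<2\varepsilon\qquad(i<j),$$
where either all $\theta_{ij}\in[\frac12,1]$ or all $\theta_{ij}\in[0,\frac12]$.

In the first case, divide by $\theta_{1j}$. Every $u_j$ with $j>1$ is then within $4\varepsilon$ of the totally bounded segment $[0,-u_1]$. This contradicts (9).

In the second case, divide by $1-\theta_{ij}$. We obtain $s_{ij}\in[0,1]$ such that $v_{ij}=u_i+s_{ij}u_j$ satisfies $\|v_{ij}\|<4\varepsilon$. For $i<j<l$,
$$(s_{il}+s_{ij}s_{jl})u_l=v_{il}-v_{ij}+s_{ij}v_{jl}.$$
Hence $\|s_{il}u_l\|<12\varepsilon$, and so $\|u_i\|<16\varepsilon$ for all $i$. This also contradicts (9), and the claim follows.

Put $A_0=A$ and choose $y_0\in A_0$. Inductively, apply the claim to $B=A_j$ and $K=\operatorname{co}\{y_0,\dots,y_j\}$ to obtain $A_{j+1}$, and choose $y_{j+1}\in A_{j+1}$. The points $y_j$ are distinct, and the segments $I_j=[y_j,y_{j+1}]$ satisfy $\operatorname{dist}(I_i,I_j)\ge\varepsilon$ for $j\ge i+2$.

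Let $\gamma\colon[0,\infty)\to C$ be the polygonal path with $\gamma(j)=y_j$. Define
$$h(x)=1+\sum_{j\ge0}(j+1)\max\Big\{0,\ 2-\frac8\varepsilon\operatorname{dist}(x,I_j)\Big\},\qquad f=\gamma\circ h.$$
On any open ball of radius $\varepsilon/4$, at most two summands are not identically zero. So $f\colon C\to C$ is continuous.

Suppose that $\|x-f(x)\|<\varepsilon/8$, and choose $j$ with $h(x)\in[j,j+1]$. Then $\operatorname{dist}(x,I_j)<\varepsilon/8$, which forces $h(x)\ge j+2$. This is a contradiction, so $f$ has no approximate fixed point net.

### A uniformly continuous map when $C$ is bounded

Following [LS] and [BKR], consider
$$\Lambda=\bigcup_{n\ge1}\operatorname{co}\{0,e_n,e_{n+1}\}\subset\ell_1.$$
We use two results of [LS, Proposition 1 and Section 5]:

* every isometric copy of $\Lambda$ in a normed space is a Lipschitz retract of that space;
* there is a Lipschitz map $g\colon\Lambda\to\Lambda$ with $\inf_v\|v-g(v)\|_1>0$.

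Translate so that $0\in C$, and let $E_0=\{x:\|x\|=0\}$. Given $x_1,\dots,x_n$, where $n\ge0$, put $F_n=E_0+\operatorname{span}\{x_1,\dots,x_n\}$ and
$$K_n=(C\cap F_n)\cup\Big\{\sum_{i\le n}\alpha_ix_i:\ |\alpha_i|\le n\Big\}.$$
The image of $K_n$ in the finite-dimensional F-normed space $F_n/E_0$ is bounded, so $K_n$ is totally bounded. By (9), we can choose $x_{n+1}\in A$ with $\operatorname{dist}(x_{n+1},K_n)\ge\varepsilon$. The resulting sequence is linearly independent modulo $E_0$.

Define $J(\sum\alpha_ne_n)=\sum\alpha_nx_n$ on finitely supported sequences. Then $J(\Lambda)\subset C$. A difference of two points of $\Lambda$ has at most four nonzero coordinates. Since $C$ is bounded, $J\colon\Lambda\to E$ is uniformly continuous.

We claim that $J|_\Lambda$ has an inverse that is uniformly continuous for $\|\cdot\|$. Otherwise there are vectors
$$w_l=\sum_{i=1}^4\alpha_{i,l}\,e_{n(i,l)},\qquad n(1,l)<\dots<n(4,l),\qquad|\alpha_{i,l}|\le1,$$
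with $\inf_l\|w_l\|_1>0$ and $\|Jw_l\|\to0$. Pass to a subsequence along which $\alpha_{i,l}\to\alpha_i$. Let $p$ be the last index with $\alpha_p\ne0$. Boundedness of $C$ gives
$$\Big\|x_{n(p,l)}+\sum_{i<p}\frac{\alpha_i}{\alpha_p}x_{n(i,l)}\Big\|\to0.$$
If $n(p,l)$ is unbounded, this contradicts $\operatorname{dist}(x_{n+1},K_n)\ge\varepsilon$. If it is bounded, the indices in the display are constant along a subsequence, which contradicts independence modulo $E_0$. This proves the claim.

Embed $\Lambda$ isometrically in $\ell_\infty$. The bounded uniformly continuous map $J^{-1}\colon J(\Lambda)\to\ell_\infty$ has a concave modulus of continuity. McShane's formula, applied in each coordinate, extends it to $C$ with the same modulus. Composing with a Lipschitz retraction onto $\Lambda$ gives a uniformly continuous $P\colon C\to\Lambda$ with $PJ=\mathrm{id}_\Lambda$.

The map $f=JgP\colon C\to C$ is uniformly continuous. If $x_\alpha-f(x_\alpha)\to0$, then
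$$\|P(x_\alpha)-g(P(x_\alpha))\|_1=\|P(x_\alpha)-P(f(x_\alpha))\|_1\to0,$$
which is impossible. ∎

## 6. Proof of Theorem 5

Let $X$ be the space and $m$ its mean. Suppose that a continuous $f\colon X\to X$ has no fixed point.

**Step 1: a suitable metric.** By compactness, finitely many continuous functions $X\to[0,1]$ define a continuous pseudometric $d_0\le1$ with $d_0(x,f(x))\ge\varepsilon>0$ for all $x$. Let $\mathcal G$ consist of $f$ and all the maps $m(\cdot,y)$. Put
$$d(x,x')=\sup\{2^{-j}d_0(\gamma x,\gamma x'):\ j\ge0,\ \gamma\text{ is a composition of }j\text{ members of }\mathcal G\}.$$
For fixed $j$, the supremum over $\gamma$ is continuous by compactness, and it is at most $2^{-j}$. So $d$ is a continuous pseudometric. Moreover $d\ge d_0$, and every member of $\mathcal G$ is $2$-Lipschitz for $d$. In particular, (3) holds.

Both $f$ and $m$ descend to the metric quotient. A continuous Hausdorff image of a compact, connected, locally connected space has the same three properties. We may therefore assume that $d$ is a metric defining the topology of $X$, with $d(x,f(x))\ge\varepsilon$ for all $x$.

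**Step 2: the scales.** Take $T=X$ and $r=\varepsilon/8$ in (1), so that $T_N=X$. Put $\alpha=8^{-k}r$. By compactness and local connectedness, there is $s>0$ with $3s\le\alpha$ such that any two points at distance at most $3s$ lie in a connected set of diameter at most $\alpha$.

Choose a finite set $F\subset X$ and a map $q\colon X\to F$, equal to the identity on $F$, with $d(x,q(x))\le s$. Then $q$ is a simplicial map $R(X,s)\to R(F,3s)$. Let $K$ be the $k$-skeleton of $R(F,3s)$. It is connected, because $R(X,s)$ is connected and $q$ is onto $F$. Choose $t>0$ with $4^{N+k+1}t\le\min\{s,\delta\}$.

**Step 3: refining chains.** We construct a chain map $\lambda\colon\mathsf C(K)\to\mathsf C(R(X,4^{k-1}t))$, equal to the identity on vertices, with the following property. If $\dim\sigma=n\ge1$, then $\lambda(\sigma)$ is a chain of $R(X,4^{n-1}t)$ whose vertices are within $8^{n-1}\alpha$ of every vertex of $\sigma$.

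For an edge, join its endpoints by a finite sequence with steps at most $t$, inside a connected set of diameter at most $\alpha$.

For $n\ge2$, let $A$ be the vertex set of the cycle $\lambda(\partial\sigma)$. Each point of $A$ is within $8^{n-2}\alpha+3s\le2\cdot8^{n-2}\alpha$ of every vertex of $\sigma$. By Lemma 7, applied with a cover of $A$ by one set, this cycle bounds in $R(m(A\times A),4^{n-1}t)$. Let $\lambda(\sigma)$ be a chain there with this boundary. The distance bound follows from (3).

**Step 4: the trace.** The map $f$ is simplicial from $R(X,4^{k-1}t)$ to $R(X,4^kt)$. By Lemma 7, again with a cover by one set, the inclusion
$$\iota\colon R(X,4^kt)\to R(X,4^{k+1}t)$$
kills homology in positive degrees. Let $\psi$ be given by Proposition 8 at scale $4^{k+1}t$. Its values are chains of $R(X,s)$ of dimension less than $k$. Thus
$$\Theta=q_\#\,\psi\,\iota_\#\,f_\#\,\lambda\colon\mathsf C(K)\to\mathsf C(K)$$
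is defined and satisfies the hypotheses of the trace principle.

Let $\sigma$ occur in $\Theta(\sigma)$. There are simplices $\sigma'$ in $\lambda(\sigma)$ and $\tau$ in $\psi(f(\sigma'))$ with $q(\tau)=\sigma$. For vertices $x\in\sigma'$ and $y\in\tau$,
$$d(x,f(x))\le d(x,q(y))+d(q(y),y)+d(y,f(x))\le r+s+5r<\varepsilon.$$
This contradiction proves the first assertion.

**Lattices.** A compact connected Hausdorff topological lattice $X$ has the mean $x\wedge y$. For $x,y\in X$, the image of $X$ under
$$z\mapsto\big(z\vee(x\wedge y)\big)\wedge(x\vee y)$$
is connected and contains $x$ and $y$. For $y=x$ this image is $\{x\}$. By compactness, it lies in any prescribed neighbourhood of $x$ once $y$ is close enough to $x$. Hence components of open sets are open. So $X$ is locally connected, and the first assertion applies. ∎
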